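# Asymptotic equivalence of pairwise interaction Gibbs point processes and Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pairwise interaction Gibbs point process is specified by an activity and an interaction function. We describe the statistical experiment generated by one large pattern when the interaction has finite range and its logarithm is only known to be Hölder continuous with exponent $s>1/2$. At every activity and temperature, and in every phase, the pattern is asymptotically equivalent in Le Cam's sense to two observations: its restriction to a grid of vanishing relative volume, and the logarithms of the unknown parameters in Gaussian noise of known covariance. Under strong spatial mixing the grid can be removed. In dimension at most four, the stationary pattern is then equivalent to observing the square roots of its intensity and pair density in Gaussian noise. This equivalence fails for every $s<1/2$. The results apply to all decision problems with bounded loss. As an example we obtain simultaneous confidence bands without any mixing assumption.

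## 1. Introduction

Gibbs point processes model attraction and repulsion between trees, cells or particles. The most widely used ones have a Papangelou conditional intensity of the form
$$\lambda(u,\mathbf x)=\beta\prod_{v\in\mathbf x}\phi(|u-v|), \tag{1.1}$$
and the statistician has to learn $\beta$ and the function $\phi$ from a single pattern. The points are dependent, the normalizing constant of the likelihood is intractable, and one parameter may have several Gibbs measures.

Three lines of earlier work bear on this problem.

- *Nonparametric estimators.* Diggle, Gates and Stibbard [11] invert an approximate integral equation, and Berthelsen and Møller [2] use Bayesian simulation. Morsli [24] proves consistency of a kernel estimator. Our starting point is the work of Ba, Coeurjolly and Cuevas-Pacheco [1]. They expand $\log\phi$ in an orthonormal basis, maximize the pseudolikelihood, and obtain an upper bound on the integrated squared error and pointwise confidence intervals. Each of these results concerns one procedure.

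- *Limit theory for finitely many statistics.* This includes asymptotic normality of the pseudolikelihood estimator [20], consistency of maximum likelihood [10], normal approximation of functionals [19] and variance lower bounds for pair statistics [14]. A nonparametric problem requires a number of statistics that grows almost as fast as the volume.

- *Asymptotic equivalence.* Regression [6], density estimation [25] and Poisson intensity estimation [5] are asymptotically equivalent to Gaussian white noise above smoothness $1/2$, and not below [7]. Such a theorem reduces estimation, testing and confidence sets to their Gaussian counterparts at once. For dependent data it is known in models with a time ordering [8, 18] or with Gaussian observations [17]. We know of no such theorem for an interacting Gibbs process.

This paper proves one. Theorem 1 holds for all Gibbs measures and confines everything non-Gaussian to a vanishing fraction of the window. Theorem 2 gives a purely Gaussian experiment under strong spatial mixing. Theorem 3 shows that its smoothness threshold $1/2$ cannot be lowered.

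The proof has two steps. First, isolated points and pairs form an exactly independent subsample, which can be replaced by Gaussian noise by [5]. Second, this noise smooths the remaining dependent data, which we transport to a Gaussian vector one dyadic level at a time. A Stein identity controls the transport under all nearby parameters, including those that are not contiguous.

Several ingredients are borrowed. Conditioning on a grid is Besag's coding idea [3], and empty neighbourhoods are used in [1]. The dyadic scheme goes back to [21], and localization by a pilot estimator to [22, 25]. Transport along a Gaussian interpolation comes from [26], and its combination with Gaussian shifts in Stein's method from [4, 12]. Those three papers bound Wasserstein distances under a single law, whereas we need one map that works in total variation for a whole family.

Section 2 presents the model and Section 3 the experiments. Section 4 gives the conditions and results, and Section 5 concludes. The proofs of the theorems are in the Supplementary Material.

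## 2. Pairwise interaction Gibbs point processes

Fix a hard core $\delta\ge0$ and a range $R>\delta$. Let $\kappa$ be the volume of $\{x\in\mathbb R^d:\delta<|x|\le R\}$ and put
$$t(r)=\frac{r^d-\delta^d}{R^d-\delta^d}.$$
The map $x\mapsto t(|x|)$ sends Lebesgue measure on this annulus to $\kappa\,dt$ on $[0,1]$. We take $\phi=0$ on $[0,\delta]$, $\phi=1$ on $(R,\infty)$, and $\phi(r)=e^{g(t(r))}$ in between.

Let $E=\{*\}\cup[0,1]$, let $\nu$ be the unit mass at $*$ plus Lebesgue measure, and let $H=L^2(\nu)$, with norm $\|\cdot\|$. The parameter is the function $\theta$ on $E$ that equals $\log\beta$ at $*$ and $g$ on $[0,1]$. Bounded functions on $E$ also denote multiplication operators on $H$.

A configuration is *admissible* if its points are more than $\delta$ apart. Let $\Lambda$ be bounded and $\omega\subset\Lambda^c$ admissible. For $\mathbf x\subset\Lambda$ define a counting measure $T$ on $E$ by
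$$T(h)=|\mathbf x|\,h(*)+\sum_{\{u,v\}}h\big(t(|u-v|)\big). \tag{2.1}$$
The sum is over pairs in $\mathbf x\cup\omega$ with at least one point in $\mathbf x$ and $\delta<|u-v|\le R$.

The law $P^\omega_{\Lambda,\theta}$ has density proportional to $e^{T(\theta)}\mathbf 1\{\mathbf x\cup\omega\text{ admissible}\}$ with respect to the unit Poisson process on $\Lambda$. Under this law, $m^\omega_{\Lambda,\theta}$ denotes the $\nu$-density of $\mathbb ET$, and $\Sigma^\omega_{\Lambda,\theta}$ the covariance operator of $T$ on $H$.

A *Gibbs measure* for $\theta$ is the law of an admissible point process $X$ whose conditional law in each bounded $\Lambda$, given $X\setminus\Lambda=\omega$, is $P^\omega_{\Lambda,\theta}$. See [9] for background.

Under condition (C.2) below there is a constant $\bar\lambda$ with $\lambda\le\bar\lambda$ on admissible configurations. Hence $P^\omega_{\Lambda,\theta}$ is stochastically dominated by a Poisson process of intensity $\bar\lambda$ [15]. By the Georgii–Nguyen–Zessin formula, its correlation function at $\mathbf u=\{u_1,\dots,u_k\}$ is
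$$\rho(\mathbf u)=\mathbb E\,\lambda(\mathbf u,X\cup\omega),\qquad \lambda(\mathbf u,\mathbf x)=\prod_{i=1}^k\lambda\big(u_i,\mathbf x\cup\{u_1,\dots,u_{i-1}\}\big)\le\bar\lambda^k. \tag{2.2}$$

## 3. Methodology

### 3.1 Comparison of experiments

The deficiency of an experiment $\{P_\theta\}$ with respect to $\{Q_\theta\}$ is the infimum, over Markov kernels $K$, of $\sup_\theta\|KP_\theta-Q_\theta\|_{TV}$. Total variation is normalized to lie in $[0,1]$. Le Cam's distance $\Delta$ is the larger of the two deficiencies [22]. Two sequences of experiments are asymptotically equivalent, written $\approx$, if $\Delta\to0$. For losses with values in $[0,1]$, every procedure in one sequence then has a counterpart in the other with the same risk up to $o(1)$, uniformly in $\theta$.

We write $\mathcal N(y,C)$ for the law of the Gaussian process $(Y(\psi))_{\psi\in H}$ with mean $\langle y,\psi\rangle$ and covariance $\langle\psi,C\psi'\rangle$.

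### 3.2 The experiments

Choose any Gibbs measure $P_\theta$ for each $\theta$ in a set $\Theta$. The experiment $\mathcal E_n$ consists in observing $X\cap W_n$, where $W_n$ is a cube of volume $n$.

Tile $W_n$ by cubic *boxes* of side $L\in[\log^2n,2\log^2n]$. The *core* of a box is the set of its points at distance more than $4R$ from its boundary. Let $\Lambda_n$ be the union of the cores. The *grid* $W_n\setminus\Lambda_n$ has volume $O(n/\log^2n)$.

Let $\omega$ be the pattern on the grid and $\hat\theta(\omega)$ the histogram estimator built from it in Section C. Put $\hat\Sigma=\Sigma^\omega_{\Lambda_n,\hat\theta(\omega)}$. The experiment $\mathcal F_n$ consists in observing $\omega$ and then
$$Y\mid\omega\ \sim\ \mathcal N\big(\theta,\hat\Sigma^{-1}\big). \tag{3.1}$$
Given $\omega$, this is a linear Gaussian model with known covariance.

For a family $(m_\theta,\Sigma_\theta)_{\theta\in\Theta}$ of means and covariances, define the Gaussian experiment
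$$\mathcal G[m,\Sigma]=\Big\{\mathcal N\big(2\sqrt{m_\theta},\ m_\theta^{-1/2}\Sigma_\theta m_\theta^{-1/2}\big):\theta\in\Theta\Big\}. \tag{3.2}$$
Under condition (C.3) below the Gibbs measure is unique, hence stationary and isotropic. Let $\rho_\theta$ be its intensity and $\mathrm{pcf}_\theta$ its pair correlation function, and set
$$q_\theta(*)=\rho_\theta,\qquad q_\theta(t(r))=\tfrac\kappa2\rho_\theta^2\,\mathrm{pcf}_\theta(r),\qquad \mathcal I_\theta=\lim_n n^{-1}\Sigma^\emptyset_{W_n,\theta}.$$
Lemma 3 shows that the limit exists. It also shows that the noise covariance in $\mathcal G[nq,n\mathcal I]$ is the identity plus an integral operator with bounded kernel.

## 4. Asymptotic properties

### 4.1 Conditions

**(C.1)** $W_n$ is a cube of volume $n\to\infty$.

**(C.2)** For some $s\in(0,1]$ and $M<\infty$, every $\theta\in\Theta$ satisfies $\|\theta\|_\infty\le M$ and $|g(t)-g(t')|\le M|t-t'|^s$. If $\delta=0$, it also satisfies $g\le0$.

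**(C.3)** $\Theta$ is convex. There are $c,C>0$ such that, for all $\theta\in\Theta$, all rectangles $B\subset\Lambda$ and all admissible $\omega,\omega'\subset\Lambda^c$, the laws of $X\cap B$ under $P^\omega_{\Lambda,\theta}$ and $P^{\omega'}_{\Lambda,\theta}$ differ in total variation by at most
$$C(1+|\Lambda|)\exp\{-c\,\mathrm{dist}(B,\omega\triangle\omega')\}.$$

Condition (C.2) covers the hard-core and the purely repulsive situations of [1]. Since $M$ is arbitrary, it restricts neither activity nor temperature. If $\delta>0$ or $d=1$, Hölder continuity in $t$ is the same as in $r$. Smoother classes are contained in the class with $s=1$.

Condition (C.3) is strong spatial mixing. It is not used in Theorem 1. The following criteria are known, and Section F recalls why their constants are uniform. See also [16].

**Proposition 1.** *Let $\Theta$ be convex and satisfy (C.2). Then (C.3) holds in each of the following cases:*

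1. *$d=1$;*
2. *$\phi\le1$ on $\Theta$ and $\sup_\Theta\beta\int(1-\phi(|x|))\,dx<e$;*
3. *$\bar\lambda\,|B(0,R)|<1$.*

### 4.2 Main results

**Theorem 1.** *Assume (C.1) and (C.2) with $s>1/2$. In every dimension,
$$\Delta(\mathcal E_n,\mathcal F_n)\to0 .$$
The Markov kernels do not depend on the choice of the Gibbs measures $P_\theta$, and the convergence is uniform in this choice. Moreover $\hat\Sigma\succeq cn$ for a constant $c>0$.*

Some part of the pattern must be kept at this level of generality. If $\theta$ has two distinct ergodic Gibbs measures, the pattern tells them apart, which no observation whose law depends on $\theta$ alone can do. Under mixing, nothing needs to be kept.

**Theorem 2.** *Assume (C.1)–(C.3) with $s>1/2$.*

*(i) If $d\le4$, then $\mathcal E_n\approx\mathcal G[nq,n\mathcal I]$.*

*(ii) In every dimension, $\{P^\emptyset_{W_n,\theta}:\theta\in\Theta\}\approx\mathcal G[m^\emptyset_{W_n},\Sigma^\emptyset_{W_n}]$.*

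*(iii) Let $d\le4$ and $a>1/4$. Uniformly in $\theta_0\in\Theta$, the restriction of $\mathcal E_n$ to $\|\theta-\theta_0\|_\infty\le n^{-a}$ is asymptotically equivalent to $\{\mathcal N(\theta,(n\mathcal I_{\theta_0})^{-1})\}$.*

The condition $d\le4$ only serves to make edge effects negligible. The neighbourhoods in (iii) can be wider than the nonparametric estimation error.

**Theorem 3.** *Assume (C.1)–(C.3) with $s<1/2$. Suppose that, for some $\theta_0$ and $c_0>0$, the set $\Theta$ contains $\theta_0+h$ whenever $\|h\|_\infty\le c_0$ and $h$ has $s$-Hölder constant at most $c_0$ on $[0,1]$. Then
$$\Delta(\mathcal E_n,\mathcal G[nq,n\mathcal I])\to1 .$$*

We spell out one consequence of Theorem 1.

**Corollary 1.** *Assume (C.1) and (C.2) with $s>1/2$, and let $\alpha\in(0,1)$. For arbitrary nonempty finite sets $\Psi_n\subset H\setminus\{0\}$, there are randomized confidence intervals for $\langle\theta,\psi\rangle$, $\psi\in\Psi_n$, of length $O(\|\psi\|\sqrt{\log(2|\Psi_n|)/n})$, whose simultaneous coverage tends to $1-\alpha$. There is also a band of width $O((\log n/n)^{s/(2s+1)})$ that covers $g$ on all of $[0,1]$ with asymptotic probability at least $1-\alpha$. Both statements are uniform over $\Theta$ and over all Gibbs measures.*

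*Proof.* In (3.1), given $\omega$, the variable $\max_\psi|Y(\psi)-\langle\theta,\psi\rangle|/\langle\psi,\hat\Sigma^{-1}\psi\rangle^{1/2}$ has a known continuous law. Its $(1-\alpha)$-quantile is at most $\sqrt{2\log(2|\Psi_n|/\alpha)}$. This gives exact intervals in $\mathcal F_n$, and Theorem 1 transfers them to $\mathcal E_n$.

For the band, take $\psi=\mathbf 1_I/|I|$ for the dyadic intervals $I$ of a length of order $(\log n/n)^{1/(2s+1)}$. Enlarge each confidence interval by $M|I|^s$ on both sides. ∎

The set $\Psi_n$ may contain the evaluations of a truncated series at any finite set of points and truncation levels. Coverage of the truncated series therefore survives a data-driven choice of the level.

## 5. Conclusion

Above smoothness $1/2$, inference on a finite-range pair interaction reduces to inference in Gaussian noise. The reduction is complete under spatial mixing, and complete up to a thin grid in general. The Markov kernels are theoretical tools, and we do not propose them as algorithms. We have not treated the endpoint $s=1/2$, infinite-range interactions, or Theorem 2(i) for $d\ge5$.

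---

# Supplementary Material

## A. Auxiliary lemmas

### A.1 Notation

Throughout, $n$ is large and $c,C$ are positive constants. We write $x\lesssim y$ for $x\le C(\log n)^Cy$. A quantity is *negligible* if it is $O(n^{-p})$ for every $p$. When $s>1/2$ we fix
$$\gamma=n^{-a},\qquad \tfrac14<a<\tfrac{s}{2s+1}.$$

A *pilot* is an estimator $\hat\theta$ with finitely many values, all in $\Theta$, such that $\|\hat\theta-\theta\|_\infty\le\gamma$ with probability tending to one uniformly in $\theta$. An estimator with uniform error $o(\gamma)$ gives a pilot by rounding to a finite net of $\Theta$.

An experiment is *locally Gaussian with information $S_\theta$* if, uniformly in $\theta_0$, its restriction to $\|\theta-\theta_0\|_\infty\le\gamma$ is asymptotically equivalent to $\{\mathcal N(S_{\theta_0}^{1/2}(\theta-\theta_0),I)\}$. We use three elementary facts.

**(a)** Informations add under products, by sufficiency.

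**(b)** If $S,S'\succeq cn$ and $\|S-S'\|\lesssim n^{3/4}$, then the information $S$ can be replaced by $S'$. Indeed $\|S^{1/2}-S'^{1/2}\|\le\|S-S'\|/(2\sqrt{cn})=o(1/\gamma)$.

**(c)** If $\mathcal P$ has a pilot and $\mathcal A,\mathcal B$ are locally Gaussian with the same information, then $\mathcal P\otimes\mathcal A\approx\mathcal P\otimes\mathcal B$. One keeps the first observation and applies to the second the local kernel at $\theta_0=\hat\theta$.

Let $W_n^+$ and $W_n^-$ be obtained from $W_n$ by adding and removing one layer of boxes. We study $\mathcal E(\Lambda,\omega)=\{P^\omega_{\Lambda,\theta}:\theta\in\Theta\}$, with $\omega\subset W_n\setminus\Lambda$, in two settings:

- **(I)** $\Lambda=\Lambda_n$;
- **(II)** (C.3) holds and $\Lambda$ is $W_n^-$, $W_n$ or $W_n^+$.

We assume that $\omega$ is *tame*. This means that it is admissible, has at most $L^{d+1}$ points in each box, and satisfies
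$$D(\omega):=\#\{(w,w')\in\omega^2:|w-w'|\le2R\}\le n/\log n.$$
By Poisson domination and Markov's inequality, $X\cap(W_n\setminus\Lambda)$ is tame with probability tending to one, uniformly over all Gibbs measures. All estimates below are uniform in $\theta$ and in tame $\omega$.

Let $N$ be the number of boxes meeting $\Lambda$, so that $n\lesssim N=o(n)$. Index them by points of $\mathbb Z^d$, with the sup norm, and let $X_i$ be the configuration in box $i$. A variable is *$r$-local at $i$* if it is a function of $(X_k)_{|k-i|\le r}$. Let $\mathcal O(i,r)=\sigma(X_k:|k-i|>r)$. We use the following local dependence property.

**(LD)** For each fixed $r$, the norm $\|\mathbb E[F\mid\mathcal O(i,r+1)]-\mathbb EF\|_\infty$ is negligible, uniformly over $i$ and over $r$-local $F$ at $i$ with $|F|\le1$.

It holds in (I), where the $X_i$ are independent. It holds in (II) by (C.3), because $L\ge\log^2n$.

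### A.2 An independent subsample

A *probe* is a ball $B(z,3R)$. It is *open* in three cases:

- it is empty;
- it contains exactly one point, and this point lies in $B(z,R)$;
- it contains exactly two points, with midpoint in $B(z,R)$ and distance $r\in(\delta,R]$.

Its *type* is "empty", "single" or $t(r)$, respectively.

Given the outside, a probe is empty with probability at least $p_0=e^{-\bar\lambda|B(0,3R)|}$. The points of an open probe interact with no outside point. Consider a family of disjoint probes, and condition on which ones are open and on the configuration outside the open ones. The types are then independent, with the law $Q_\theta$ proportional to the weights
$$1,\qquad \beta|B(0,R)|,\qquad \tfrac12\kappa\beta^2|B(0,R)|\,e^{g(t)}\,dt. \tag{A.1}$$
Given its type, the content of a probe has a law that does not depend on $\theta$.

An open probe contributes $0$, $h(*)$ or $2h(*)+h(t)$ to $T(h)$. Let $\mu_\theta$ and $\Gamma_\theta$ be the mean density and the covariance operator of this contribution under $Q_\theta$. A variable with an atom of mass $p$ at zero has variance at least $p$ times its second moment. Hence
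$$c\le\mu_\theta\le C,\qquad c\preceq\Gamma_\theta\preceq C. \tag{A.2}$$
By (A.1), $\Gamma_\theta-\mu_\theta$ has a bounded kernel that is Lipschitz in $\theta$ for the sup norms, and $\Gamma_\theta$ is the derivative of $\theta\mapsto\mu_\theta$.

**Lemma 1.** *Let $s>1/2$ and $n\lesssim N\le n$. A sample of size $N$ from $Q_\theta$ has a pilot. It is asymptotically equivalent to an experiment $\mathcal W$ that has a pilot and is locally Gaussian with information $N\Gamma_\theta$.*

*Proof.* Encode the type $t$ by $t/2$, and the two other types by uniform variables on $(\frac12,\frac34]$ and $(\frac34,1]$. This gives an equivalent sample from a density $f_\theta$ on $[0,1]$. It is bounded above and away from zero, and its Haar coefficients at level $j$ are $O(2^{-j(s+1/2)})$.

We use the theorem of [5]. Over a class of densities that is bounded away from zero and compact in the Besov spaces $B^{1/2}_{2,2}$ and $B^{1/2}_{4,4}$, with norms defined by Haar coefficients, a sample of size $N$ is asymptotically equivalent to white noise with drift $2\sqrt{Nf}$. The closure of our class qualifies because $s>1/2$. Let $\mathcal W$ be this white noise experiment.

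In both experiments a dyadic histogram estimates $f_\theta$ with uniform error $O((\log N/N)^{s/(2s+1)})=o(\gamma)$. By (A.1), $\theta$ is a Lipschitz function of $f_\theta$, so both have pilots.

Finally, for $\|h\|_\infty\le\gamma$,
$$2\sqrt{f_{\theta_0+h}}-2\sqrt{f_{\theta_0}}=\sqrt{f_{\theta_0}}\,\ell_h+O(\gamma^2),$$
where the score $\ell_h$ is linear in $h$ and $\int f_{\theta_0}\ell_h^2=\langle h,\Gamma_{\theta_0}h\rangle$. Since $\sqrt N\gamma^2\to0$, the last claim follows. ∎

Fix an ordered family of at least $cL^d$ disjoint probes in each core. Obtain $X^\circ$ from $X$ by emptying the first two open probes of every box, and let $T^\circ$ be the statistic (2.1) of $X^\circ$. Let $\Omega_0$ be the event that every box has at least two open probes and at most $L^{d+1}$ points of $X^\circ$.

**Lemma 2.** *In both settings $P(\Omega_0^c)$ is negligible. Conditionally on $\Omega_0$:*

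- *the $2N$ erased types are independent with law $Q_\theta$, and independent of $X^\circ$;*
- *the laws of $X^\circ$ form an experiment $\mathcal R$ with densities proportional to $e^{T^\circ(\theta)}$ with respect to a fixed measure;*
- *the field $(X_i^\circ)$ satisfies (LD).*

*If $s>1/2$, then $\mathcal E(\Lambda,\omega)\approx\mathcal R\otimes\mathcal W\otimes\mathcal W$.*

*Proof.* Condition on everything outside a box. Its number of open probes dominates a binomial variable with parameters $\lceil cL^d\rceil$ and $p_0$. Its number of points is dominated by a Poisson variable of mean $\bar\lambda L^d$. So the box violates $\Omega_0$ with negligible conditional probability, and $P(\Omega_0^c)$ is negligible.

For the same reason, conditioning on $\Omega_0$ changes negligibly the conditional law of a bounded number of boxes given all the others. Thus (LD) persists. It passes to $X^\circ$ because $X_i^\circ$ is a function of $X_i$.

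Neither $\Omega_0$ nor $X^\circ$ depends on the erased contents. Integrating these out contributes a factor that depends on $\theta$ only. This proves the first two items.

Emptied probes remain open, so $X^\circ$ determines which probes were emptied. The law of $X$ given $X^\circ$ and the types is therefore free of $\theta$. Lemma 1 now gives the equivalence. ∎

### A.3 The covariance operator

Call a family $(m_\theta,\Sigma_\theta)$ on a convex set $\Theta$ *regular* if $cn\le m_\theta\le Cn$, $\Sigma_\theta\succeq cn$, and $\Sigma_\theta=m_\theta+k_\theta$ for a symmetric kernel $k_\theta$ such that
$$|k_\theta|\lesssim n,\qquad |k_\theta-k_{\theta'}|\lesssim n\|\theta-\theta'\|_\infty+1,\qquad m_{\theta+h}-m_\theta=\int_0^1\Sigma_{\theta+uh}h\,du. \tag{A.3}$$

**Lemma 3.** *(i) In both settings, $m=m^\omega_{\Lambda,\theta}$ and $\Sigma=\Sigma^\omega_{\Lambda,\theta}$ satisfy $cn\le m\le Cn$ and $\Sigma\succeq cn$. Moreover $\Sigma=m+k+k^\partial$, where the kernel $k$ satisfies $|k|\lesssim n$ and the operator $k^\partial$ has norm at most $CD(\omega)$ on $L^\infty$ and on $H$.*

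*(ii) Under (C.3), the families $(m^\emptyset_{W_n},\Sigma^\emptyset_{W_n})$ and $(nq,n\mathcal I)$ are regular. In setting (II), $\|\Sigma^\omega_{\Lambda,\theta}-n\mathcal I_\theta\|\lesssim n^{1-1/d}$.*

*Proof.* (i) The expected number of open probes is at least $cn$. Conditioning as before (A.1) and using (A.2) gives $m\ge cn$ and $\Sigma\succeq cn$. This does not require $\omega$ to be tame. The bound $m\le Cn$ follows from (2.2) and $|\omega|\le n$.

Call *item* a point or a pair counted in (2.1). Expand $\mathrm{Cov}(T(h),T(h'))$ over couples of items, using (2.2). There are three kinds of terms.

An item coupled with itself gives $\int hh'm\,d\nu$.

Two items $\{u,w\}$ and $\{u,w'\}$ with distinct $w,w'\in\omega$ give
$$\langle h,k^\partial h'\rangle=\sum_{w\ne w'}\int h(t(|u-w|))\,h'(t(|u-w'|))\,\rho(u)\,du,$$
where the integral is over those $u\in\Lambda$ for which both distances lie in $(\delta,R]$. By Hölder's inequality this is at most $\bar\lambda\kappa D(\omega)\|h\|_p\|h'\|_{p'}$ for conjugate exponents.

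In every other term, each item that is a pair has its own integration variable, whose image under $t$ is at most $\kappa\,dt$. These terms therefore have a kernel. Couples at distance at most $CL$ contribute $\lesssim n$ to it, by (2.2) and tameness. For more distant couples, with random points $\mathbf u$ and $\mathbf u'$, the integrand is
$$\rho(\mathbf u\cup\mathbf u')-\rho(\mathbf u)\rho(\mathbf u')=\mathrm{Cov}\big(\lambda(\mathbf u,X\cup\omega),\lambda(\mathbf u',X\cup\omega)\big). \tag{A.4}$$
It is negligible by (LD), and so is the total contribution of these couples.

(ii) For the stationary process, (C.3) makes (A.4) decay exponentially with the distance. The same expansion, taken per unit volume, therefore converges and defines an operator $\mathcal I_\theta$ equal to $q_\theta$ plus a bounded kernel.

Let $\mathbf u$ have at most four points, diameter at most $CL$, and distance at least $L$ from $\Lambda^c$. By (C.3), the values of $\rho(\mathbf u)$ under $P^\omega_{\Lambda,\theta}$ and under the stationary law differ negligibly. The remaining nearby couples lie in a boundary layer of volume $\lesssim n^{1-1/d}$, and $D(\omega)\lesssim n^{1-1/d}$. Hence $\Sigma^\omega_{\Lambda,\theta}-n\mathcal I_\theta$ has norm $\lesssim n^{1-1/d}$ on $L^\infty$ and on $H$, and $\|m^\omega_{\Lambda,\theta}-nq_\theta\|_\infty$ obeys the same bound. In particular $\mathcal I_\theta$ is the limit defined in Section 3.2.

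The last identity in (A.3) holds in $W_n$ because the model is an exponential family. It passes to the limit, as do the bounds in (i).

It remains to prove the second bound in (A.3). For $\mathbf u$ with at most four points and diameter at most $CL$, differentiate (2.2) along a segment of $\Theta$ with direction $h$:
$$\dot\rho(\mathbf u)=\mathbb E\,\dot\lambda(\mathbf u,X)+\mathrm{Cov}\big(\lambda(\mathbf u,X),T(h)\big).$$
The first term is $O(\|h\|_\infty)$. In the second, the items within distance $CL$ of $\mathbf u$ contribute $\lesssim\|h\|_\infty$. The others contribute a negligible multiple of $\|h\|_\infty$, by (LD). Summing over nearby couples gives the bound in $W_n$. It also holds for $n\mathcal I$, since the stationary correlations are negligibly close to those at the centre of $W_n$. ∎

## B. Gaussian approximation of exponential families

This section does not refer to point processes. Let $(X_i)$ be a field indexed by at most $n$ points of $\mathbb Z^d$ and satisfying (LD). Let $\xi_i$ be nonnegative random measures on $E$, with $\xi_i$ being $1$-local at $i$, such that
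$$\xi_i(E)\lesssim1,\qquad \mathbb E\xi_i\lesssim\nu. \tag{B.1}$$
Put $T=\sum_i\xi_i$. For $\|h'\|_\infty\le n^{-1/4}$, let $\mathbb E'$ denote expectation under the law with density proportional to $e^{T(h')}$.

**Lemma 4.** *Fix $r$.*

*(i) If $F$ is $r$-local, then $|\mathbb E'F-\mathbb EF|\lesssim\|h'\|_\infty\mathbb E|F|$, up to a negligible multiple of $\|F\|_\infty$.*

*(ii) If $F_i$ is $r$-local at $i$, takes values in a Euclidean space and satisfies $\|F_i\|\le1$, then $\mathbb E'\|\sum_i(F_i-\mathbb E'F_i)\|^2\le Cn$.*

*Proof.* (i) Let $F$ be $r$-local at $i$. Only boundedly many $\xi_k$ fail to be $\mathcal O(i,r+1)$-measurable. Given this $\sigma$-field, the tilted law therefore has a density, with respect to the original one, that differs from $1$ by $\lesssim\|h'\|_\infty$. Apply (LD) to $F$ and $|F|$.

(ii) Let $\varepsilon=n^{-1/5}$, so that $|\xi_k(h')|\le\varepsilon$. We prove the following by induction on $p$. For every $r$ there is $r'(p,r)>r$ such that $\mathbb E'[F\mid\mathcal O(i,r')]$ has essential oscillation $O(\varepsilon^p)$, for all $h'$ as above and all $r$-local $F$ at $i$ with $|F|\le1$.

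The case $p=0$ is trivial. For the induction step put $r_1=r'(p,r)$, $r_2=r'(p,r_1+2)$ and $\mathcal O=\mathcal O(i,r_2)$. Let the subscript $u\in[0,1]$ refer to the tilt by $uh'$. Then
$$\frac d{du}\mathbb E_u[F\mid\mathcal O]=\sum_{|k-i|\le r_2+1}\mathrm{Cov}_u\big(F,\xi_k(h')\mid\mathcal O\big).$$
If $|k-i|>r_1+1$, then $\xi_k$ is $\mathcal O(i,r_1)$-measurable, so the covariance is $O(\varepsilon^{p+1})$. Otherwise $F$, $\xi_k(h')$ and their product are $(r_1+2)$-local at $i$, so the covariance has oscillation $O(\varepsilon^{p+1})$. At $u=0$ the oscillation of $\mathbb E_u[F\mid\mathcal O]$ is negligible by (LD). Integrating in $u$ completes the induction.

Take $p=5$ and apply the claim to $\langle x,F_i\rangle$ for unit vectors $x$. This gives $|\mathbb E'\langle F_i-\mathbb E'F_i,F_k-\mathbb E'F_k\rangle|\le C/n$ whenever $|i-k|>C$, and (ii) follows. ∎

The *family generated by* a random vector $U$ consists of the laws of $U$ under the tilts proportional to $e^{\langle h,U\rangle}$, indexed by $h$.

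**Lemma 5.** *Let $U_\alpha=B_\alpha V+B'_\alpha\zeta$ for $0\le\alpha\le\pi/2$. Here $V$ is a bounded random vector, $\zeta$ is an independent centred Gaussian vector, the matrices are smooth in $\alpha$, and each $B'_\alpha\zeta$ is nondegenerate. Put $w_\alpha(x)=\mathbb E[\dot U_\alpha\mid U_\alpha=x]$. On any parameter set, the Le Cam distance between the families generated by $U_0$ and $U_{\pi/2}$ is at most
$$\sup_h\int_0^{\pi/2}\mathrm{sd}_{\alpha,h}\langle h,w_\alpha(U_\alpha)\rangle\,d\alpha,$$
where $\mathrm{sd}_{\alpha,h}$ is the standard deviation under the tilt by $e^{\langle h,U_\alpha\rangle}$.*

*Proof.* By Gaussian regression, $w_\alpha(x)$ is a linear function of $x$ and $\mathbb E[V\mid U_\alpha=x]$. The derivative of the latter is a linear image of a conditional covariance of $V$, hence bounded. So $w$ is smooth and globally Lipschitz in $x$, and its flow $\Phi_\alpha$ consists of diffeomorphisms.

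The law $p_\alpha$ of $U_\alpha$ solves $\partial_\alpha p_\alpha+\mathrm{div}(w_\alpha p_\alpha)=0$, so $\Phi_\alpha$ maps $p_0$ to $p_\alpha$. The tilted law of $U_\alpha$, pulled back by $\Phi_\alpha$, therefore has $p_0$-density
$$\ell_\alpha(x)=e^{\langle h,\Phi_\alpha(x)\rangle}\big/\,\mathbb Ee^{\langle h,U_\alpha\rangle}.$$
Differentiation gives
$$\partial_\alpha\ell_\alpha=\big(\langle h,w_\alpha\circ\Phi_\alpha\rangle-\mathbb E_{\alpha,h}\langle h,w_\alpha(U_\alpha)\rangle\big)\ell_\alpha .$$
Thus $\|\ell_{\pi/2}-\ell_0\|_{L^1(p_0)}$ is bounded by the stated integral. The bijection $\Phi_{\pi/2}$ does not depend on $h$, so this bounds both deficiencies. ∎

Let $H_j\subset H$ consist of the functions that are constant on dyadic intervals of length $2^{-j}$. Let $\Pi_j$ be the orthogonal projection on $H_j$. It extends to measures, with $\|\Pi_j\xi\|\le2^{j/2}\xi(E)$. For $s>1/2$, fix $J$ such that $2^J\asymp n^b$ with $1/(2s)<b<1$.

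**Proposition 2.** *Let $s>1/2$. Let $Z$ be a centred Gaussian vector in $H_J$, independent of $(X_i)$, with covariance $\succeq\sigma$, where $n\lesssim\sigma$. Put $U=\Pi_J(T-\mathbb ET)+Z$ and $S=\mathrm{Cov}\,U$. Let $A_j$ be the projection of $H_J$ on $H_j$ that is orthogonal for $\langle\cdot,S\cdot\rangle$. Assume
$$\|A_jh\|_\infty\lesssim\|h\|_\infty\qquad(h\in H_J,\ j\le J). \tag{B.2}$$
Then, on the parameter set
$$\{h\in H_J:\ \|h\|_\infty\le\gamma,\ \ \|h-\Pi_jh\|_\infty\le2M2^{-js}\text{ for all }j\},$$
the family generated by $U$ is asymptotically equivalent to the family generated by a centred Gaussian vector $G$ with covariance $S$.*

*Proof.* In Steps 1–3 we fix $j\le J$ and replace $U,Z,G,S$ by their projections on $H_j$. We write $U(f)=\langle U,f\rangle$.

*Step 1: a Stein identity.* Write $Z=\sqrt\sigma\zeta+Z'$, with $\zeta$ standard Gaussian in $H_j$ and independent of $Z'$. Let $S_T=\mathrm{Cov}(\Pi_jT)$. For $f\in H_j$ define
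$$\eta_i=\xi_i(f)-\mathbb E\xi_i(f),\qquad \bar\eta_i=\mathbb E[\eta_i\mid\mathcal O(i,2)],\qquad V_i=\sum_{|k-i|\le3}\Pi_j\xi_k,$$
$$v_i=V_i/\sqrt\sigma,\qquad \chi_i=\exp\big(-\langle v_i,\zeta\rangle-\|v_i\|^2/2\big).$$
By (B.1), $\|v_i\|^2\lesssim2^j/n=o(1)$. By (LD), $\bar\eta_i$ is bounded by a negligible multiple of $\|f\|_\infty$.

Let $F$ be a smooth test function with compact support. The vector $U-V_i$ is a function of $Z$ and of $\mathcal O(i,2)$-measurable variables. Shifting $\zeta$ therefore gives
$$0=\mathbb E\big[(\eta_i-\bar\eta_i)F(U-V_i)\big]=\mathbb E\big[(\eta_i-\bar\eta_i)\chi_iF(U)\big].$$
Sum over $i$, and use Gaussian integration by parts for $Z(f)$ and $\langle S_Tf,\zeta\rangle$. We obtain
$$\mathbb E[U(f)F(U)]=\mathbb E\langle Sf,\nabla F(U)\rangle+\mathbb E[\Xi(f)F(U)], \tag{B.3}$$
where
$$\Xi(f)=\sum_i\eta_i(1-\chi_i)+\sum_i\bar\eta_i\chi_i-\sigma^{-1/2}\langle S_Tf,\zeta\rangle .$$

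*Step 2: the remainder under a tilt.* Let $h'\in H_j$ satisfy $\|h'\|_\infty\lesssim\gamma$, and tilt by $e^{U(h')}$. We claim that
$$\mathrm{sd}'\,\Xi(f)\lesssim\big(2^{j/2}+\sqrt n\,\gamma\big)\|f\|_\infty. \tag{B.4}$$
We may take $\|f\|_\infty=1$. Under the tilt, $(X_i)$ has the law of Lemma 4, and $\zeta'=\zeta-\sqrt\sigma h'$ is standard Gaussian and independent of it. Put
$$\eta_i'=\eta_ie^{-V_i(h')},\qquad r_i=e^{-\langle v_i,\zeta'\rangle-\|v_i\|^2/2}-1+\langle v_i,\zeta'\rangle .$$
Up to an additive constant,
$$\Xi(f)=\sum_i(\eta_i-\eta_i')+\sigma^{-1/2}\Big\langle\sum_i\eta_i'V_i-S_Tf,\ \zeta'\Big\rangle-\sum_i\eta_i'r_i+\sum_i\bar\eta_i\chi_i .$$

The first sum has local terms of size $\lesssim\gamma$. By Lemma 4(ii), its standard deviation is $\lesssim\sqrt n\gamma$.

For the second term, Lemma 4(ii) shows that $\sum_i\eta_i'V_i$ has total variance $\lesssim n2^j$. By (LD), $S_Tf$ equals $\sum_i\mathbb E\eta_iV_i$ up to a negligible error. At each point of $E$ we have $V_i\ge0$ and $\mathbb EV_i\lesssim1$, so Lemma 4(i) gives
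$$\|\mathbb E'\eta_i'V_i-\mathbb E\eta_iV_i\|_\infty\lesssim\gamma .$$
The second term thus has second moment $\lesssim\sigma^{-1}(n2^j+n^2\gamma^2)\lesssim2^j+n\gamma^2$.

For the third term let $c_{ik}=\langle v_i,v_k\rangle\in[0,1]$. Given $(X_i)$, the expectation of $r_ir_k$ is $e^{c_{ik}}-1-c_{ik}\le c_{ik}^2$. Since $c_{ik}\lesssim2^j/n$, the second moment of this term is
$$\lesssim\frac{2^j}n\,\mathbb E'\sum_{i,k}c_{ik}=\frac{2^j}{n\sigma}\,\mathbb E'\Big\|\sum_iV_i\Big\|^2\lesssim\frac{2^j}{n^2}\,(n^2+n2^j)\lesssim2^j,$$
by both parts of Lemma 4.

The last sum is negligible in $L^2$, because $\mathbb E'\chi_i^2\le C$. This proves (B.4).

*Step 3: one dyadic level.* Take $G$ independent of everything else. Put $A=A_{j-1}$, with $A_{-1}=0$, and define on $H_j$
$$U_\alpha(f)=U(Af)+\cos\alpha\;U(f-Af)+\sin\alpha\;G(f-Af).$$
This path satisfies the assumptions of Lemma 5. Its velocity vanishes on $H_{j-1}$.

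Now let $Af=0$, so that $\langle Sf,\cdot\rangle$ vanishes on $H_{j-1}$. Shifting $U$ by $Sf$ then shifts $U_\alpha$ by $\cos\alpha\,Sf$, and shifting $G$ by $Sf$ shifts it by $\sin\alpha\,Sf$. Apply (B.3) to $U$ and Gaussian integration by parts to $G$. The gradient terms cancel, and
$$\mathbb E\big[(-\sin\alpha\,U(f)+\cos\alpha\,G(f))F(U_\alpha)\big]=-\sin\alpha\;\mathbb E[\Xi(f)F(U_\alpha)].$$
With $h_j=A_jh-A_{j-1}h$, this gives
$$\langle A_jh,w_\alpha(U_\alpha)\rangle=-\sin\alpha\;\mathbb E[\Xi(h_j)\mid U_\alpha].$$

The tilt by $e^{U_\alpha(A_jh)}$ is a function of $U_\alpha$, so it leaves this conditional expectation unchanged. On $(X,Z)$ it is the tilt of Step 2 with $h'=A_{j-1}h+\cos\alpha\,h_j$, and $\|h'\|_\infty\lesssim\gamma$ by (B.2). Conditioning does not increase the variance, so (B.4) applies.

Let $\mathcal U_j$ be the family generated by $\Pi_jU$, taken at the parameter $A_jh$, with $\mathcal U_{-1}$ trivial. Let $\mathcal N_j$ be the family generated by $G$, taken at the parameter $h_j$. Lemma 5 gives
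$$\Delta(\mathcal U_j,\ \mathcal U_{j-1}\otimes\mathcal N_j)\lesssim\big(2^{j/2}+\sqrt n\gamma\big)\sup_h\|h_j\|_\infty. \tag{B.5}$$

*Step 4: summation.* For $j\ge1$ we have $h_j=(A_j-A_{j-1})(h-\Pi_{j-1}h)$. So (B.2) gives $\|h_j\|_\infty\lesssim\min(\gamma,2^{-js})$ for all $j$. The right side of (B.5) is then
$$\lesssim\gamma^{1-1/(2s)}+\sqrt n\,\gamma^2,$$
which is bounded by a negative power of $n$. There are $O(\log n)$ levels, so $\mathcal U_J\approx\bigotimes_{j\le J}\mathcal N_j$. The $h_j$ are the components of $h$ in $S$-orthogonal subspaces, so this product is equivalent to the family generated by $G$. ∎

## C. Proof of Theorem 1

**Proposition 3.** *Let $s>1/2$. In both settings, $\mathcal R\otimes\mathcal W$ is locally Gaussian with information $\Sigma^\omega_{\Lambda,\theta}-N\Gamma_\theta$, and $\mathcal E(\Lambda,\omega)$ is locally Gaussian with information $\Sigma^\omega_{\Lambda,\theta}$.*

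*Proof.* The second statement follows from the first, Lemmas 1 and 2, and fact (a).

Fix $\theta_0$, omit it from the notation, and put $h=\theta-\theta_0$. Work under $\theta_0$, conditionally on $\Omega_0$. Write $T^\circ=\sum_i\xi_i$ by assigning each item to the box of its lexicographically first point in $X^\circ$. Then (B.1) holds by (2.2), tameness and the definition of $\Omega_0$. Property (LD) holds by Lemma 2. The experiment $\mathcal R$ consists of the tilts by $e^{T^\circ(h)}$.

We first replace $h$ by $\Pi_Jh$. The symmetrized Kullback divergence between the two tilts is the average of $\mathrm{Var}\,T^\circ(h-\Pi_Jh)$ along the segment joining them. By Lemma 4(ii), it is $\lesssim n2^{-2Js}$, which tends to zero polynomially. The same bound holds in any Gaussian shift experiment with information of norm $\lesssim n$.

By Lemma 1 and sufficiency, the local version of $\mathcal R\otimes\mathcal W$ is therefore asymptotically equivalent to the family generated by $U=\Pi_J(T^\circ-\mathbb ET^\circ)+Z$, taken at $\Pi_Jh$. Here $Z$ has covariance $N\Pi_J\Gamma\Pi_J$, which is $\succeq cN$ on $H_J$.

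Given $\Omega_0$, the statistic $T$ is $T^\circ$ plus $2N$ independent probe contributions. Conditioning on $\Omega_0$ changes the covariance of $\Pi_JT$ negligibly, by Poisson domination. Hence
$$S=\mathrm{Cov}\,U=\Pi_J(\Sigma-N\Gamma)\Pi_J+\text{a negligible matrix}. \tag{C.1}$$

It remains to check (B.2). By Lemma 3(i) and $N=o(n)$, we have $S\succeq cn$, and $S$ has norm $\lesssim n$ for both $\|\cdot\|$ and $\|\cdot\|_\infty$. For $f\in H_J$, the vector $x=A_jf$ thus satisfies $\|x\|\lesssim\|f\|$. The equation $\Pi_jSx=\Pi_jSf$ reads
$$(\Pi_jm)\,x=\Pi_jSf-\Pi_jkx-\Pi_j(k^\partial-N\Gamma+\text{negligible})\,x.$$
The left side has sup norm at least $cn\|x\|_\infty$. The first two terms on the right have sup norm $\lesssim n\|f\|_\infty+n\|x\|\lesssim n\|f\|_\infty$. The third has sup norm $o(n)\|x\|_\infty$. This proves (B.2).

Proposition 2 now gives the Gaussian family with covariance $S$, taken at $\Pi_Jh$. By (C.1), fact (b), and the replacement of $\Pi_Jh$ by $h$, it is asymptotically equivalent to the Gaussian shift with information $\Sigma-N\Gamma$. ∎

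*Proof of Theorem 1.* The probes centred at the interior vertices of the tiling lie in the grid, and there are at least $N/2$ of them. With probability tending to one, at least $\lfloor p_0N/4\rfloor$ are open. The types of the first $\lfloor p_0N/4\rfloor$ then form a sample from $Q_\theta$, whatever the Gibbs measure. Let $\hat\theta(\omega)$ be the pilot of Lemma 1 for this sample, and a fixed element of $\Theta$ if too few probes are open.

With probability tending to one, uniformly over all Gibbs measures, $\omega$ is tame and $\|\hat\theta(\omega)-\theta\|_\infty\le\gamma$. Given $\omega$, the rest of the pattern has law $P^\omega_{\Lambda_n,\theta}$. Keep $\omega$, and apply the kernels of Proposition 3 for setting (I) and $\theta_0=\hat\theta(\omega)$. They convert this law into (3.1), and back, with error $o(1)$ in total variation.

These kernels are compositions of conditional laws, flows and a fixed kernel from [5], so they are measurable in $\omega$. They do not involve the choice of $P_\theta$. The bound $\hat\Sigma\succeq cn$ was shown in the proof of Lemma 3(i). ∎

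## D. Proof of Theorem 2

For a regular family put $y_\theta=2\sqrt{m_\theta}$ and $C_\theta=m_\theta^{-1/2}\Sigma_\theta m_\theta^{-1/2}$. From (A.3) we get $C_\theta\succeq c$ and $\|C_\theta\|\lesssim1$. We also get, for $\|h\|_\infty\le\varepsilon$ with $\varepsilon\ge1/n$,
$$\|C_{\theta+h}-C_\theta\|_{HS}\lesssim\varepsilon,\qquad \big\|y_{\theta+h}-y_\theta-m_\theta^{-1/2}\Sigma_\theta h\big\|_\infty\lesssim\sqrt n\,\varepsilon^2, \tag{D.1}$$
where $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm. By the formula for the Gaussian Kullback divergence, the first bound implies
$$\|\mathcal N(y,C_{\theta+h})-\mathcal N(y,C_\theta)\|_{TV}\lesssim\varepsilon. \tag{D.2}$$

**Lemma 6.** *Let $s>1/2$ and let $(m,\Sigma)$ be regular. Then $\mathcal G[m,\Sigma]$ is locally Gaussian with information $\Sigma_\theta$ and has a pilot. Moreover
$$\mathcal G[m,\Sigma]\approx\mathcal G[m/2,\Sigma/2]\otimes\mathcal G[m/2,\Sigma/2].$$*

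*Proof.* Since $\sqrt n\gamma^2\to0$ polynomially, (D.1) and (D.2) reduce the local experiment at $\theta_0$ to $\mathcal N(m_{\theta_0}^{-1/2}\Sigma_{\theta_0}h,C_{\theta_0})$. Its information is $\Sigma_{\theta_0}$.

For the pilot let $\varepsilon=n^{-s/(2s+1)}$. The set $\Theta$ has an $\varepsilon$-net for the sup norm whose log-cardinality is $O(\varepsilon^{-1/s})=O(n\varepsilon^2)$. Let $\tilde\theta$ maximize $2Y(y_\vartheta)-\|y_\vartheta\|^2$ over the net, and let $\theta'$ be a net point nearest to $\theta$. Then
$$\|y_{\tilde\theta}-y_\theta\|^2\le\|y_{\theta'}-y_\theta\|^2+2(Y-y_\theta)(y_{\tilde\theta}-y_{\theta'}).$$
By a union bound, the last term is $\lesssim\sqrt n\varepsilon\|y_{\tilde\theta}-y_{\theta'}\|$ with probability tending to one. Regularity gives
$$c\sqrt n\|h\|\le\|y_{\theta+h}-y_\theta\|\lesssim\sqrt n\|h\|,$$
where the lower bound comes from $\langle h,m_{\theta+h}-m_\theta\rangle\ge cn\|h\|^2$. Hence $\|\tilde\theta-\theta\|\lesssim\varepsilon$.

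The derivative of $\log m_\theta$ in the direction $h$ is $h+k_\theta h/m_\theta$. Consequently
$$\big\|2\log(y_\theta/y_{\tilde\theta})-(\theta-\tilde\theta)\big\|_\infty\lesssim\varepsilon .$$
Partition $E$ into $\{*\}$ and intervals of length of order $\varepsilon^{1/s}$. On each cell $I$, the function $\theta-\tilde\theta$ is constant up to $O(\varepsilon)$. With probability tending to one, $|Y(\mathbf 1_I)/\langle y_\theta,\mathbf 1_I\rangle-1|\lesssim\varepsilon$ for all $I$. The estimator equal to $\tilde\theta+2\log\big(Y(\mathbf 1_I)/\langle y_{\tilde\theta},\mathbf 1_I\rangle\big)$ on $I$ thus has uniform error $\lesssim\varepsilon$, and it yields a pilot $\hat\theta$.

Finally, let $Y,Y'$ be independent observations from $\mathcal G[m/2,\Sigma/2]$. Then $(Y+Y')/\sqrt2$ is an observation from $\mathcal G[m,\Sigma]$. The variable $(Y-Y')/\sqrt2$ is independent of it and has law $\mathcal N(0,C_\theta)$. By (D.2), it can be replaced by a draw from $\mathcal N(0,C_{\hat\theta})$, with $\hat\theta$ computed from $(Y+Y')/\sqrt2$. ∎

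*Proof of Theorem 2.* Consider setting (II), and let $(m,\Sigma)$ be any regular family with $\|\Sigma^\omega_{\Lambda,\theta}-\Sigma_\theta\|\lesssim n^{3/4}$. Since $N=o(n)$, the family $(m/2-N\mu,\Sigma/2-N\Gamma)$ is also regular. Denote its Gaussian experiment by $\mathcal G'$, and put $\mathcal G''=\mathcal G[m/2,\Sigma/2]$. Then
$$\mathcal E(\Lambda,\omega)\approx\mathcal W\otimes(\mathcal R\otimes\mathcal W)\approx\mathcal W\otimes\mathcal G'\otimes\mathcal G''\approx\mathcal G''\otimes\mathcal G''\approx\mathcal G[m,\Sigma]. \tag{D.3}$$
The four steps are justified as follows.

1. The first is Lemma 2.
2. The second is fact (c) with the pilot of $\mathcal W$. Both $\mathcal R\otimes\mathcal W$ and $\mathcal G'\otimes\mathcal G''$ have information $\Sigma-N\Gamma$, by Proposition 3, Lemma 6 and facts (a) and (b).
3. The third is fact (c) with the pilot of $\mathcal G''$. Both $\mathcal W\otimes\mathcal G'$ and $\mathcal G''$ have information $\Sigma/2$.
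4. The fourth is Lemma 6.

Taking $\Lambda=W_n$, $\omega=\emptyset$ and the exact moments proves (ii).

For (i), let $d\le4$. Then $n^{1-1/d}\le n^{3/4}$, so by Lemma 3(ii) the chain (D.3) applies with $(m,\Sigma)=(nq,n\mathcal I)$.

Given the stationary pattern in $W_n$, condition on its part $\omega$ in $W_n\setminus W_n^-$, which is tame with probability tending to one. The rest has law $P^\omega_{W_n^-,\theta}$, and (D.3) converts it into the Gaussian observation.

Conversely, (D.3) converts the Gaussian observation into a sample from $P^\emptyset_{W_n^+,\theta}$, up to $o(1)$ in total variation. By (C.3), the restriction of this law to $W_n$ is negligibly close to the stationary one. This proves (i).

Part (iii) follows from (i) and Lemma 6, since the exponent in the definition of $\gamma$ can be chosen arbitrarily close to $1/4$. ∎

## E. Proof of Theorem 3

As in [7], we use a problem of guessing signs. Let $K=\lceil n^{b}\rceil$, $\varepsilon=c_0K^{-s}/2$ and $\tau=(K/n)^{1/4}$. Since $s<1/2$, we can choose $b>1$ so close to $1$ that $\varepsilon\sqrt n/\tau$ grows like a power of $n$.

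Let $\psi_k$ be the tent function of height one on $[(k-1)/K,k/K]$. For $z\in\{-1,1\}^K$ put $h_z=\varepsilon\sum_kz_k\psi_k$. Then $\theta_0+h_z\in\Theta$ and $\|h_z\|^2=\varepsilon^2/3$. A decision is a vector $x\in[-\tau,\tau]^K$. It *succeeds* if $\sum_kx_kz_k\ge c_1\varepsilon\sqrt{nK}$, where $c_1>0$ is a small constant.

In the Gaussian experiment put $x_k=\sqrt K\,(Y-y_{\theta_0})(\sqrt{q_{\theta_0}}\,\psi_k)$. By (D.1) and a Gaussian maximal inequality, $\max_k|x_k|\lesssim1$ with probability tending to one. So truncation to $[-\tau,\tau]$ has no asymptotic effect. Again by (D.1), the mean of $\sum_kx_kz_k$ is
$$\sqrt{nK}\,\varepsilon^{-1}\big(\langle h_z,\mathcal I_{\theta_0}h_z\rangle+o(\varepsilon^2)\big)\ge2c_1\varepsilon\sqrt{nK}.$$
Its standard deviation is $\lesssim\sqrt K$. The decision therefore succeeds with probability tending to one, uniformly in $z$.

In $\mathcal E(W_n^+,\emptyset)$, give $z$ a prior weight proportional to the normalizing constant of $P^\emptyset_{W_n^+,\theta_0+h_z}$. The posterior is then proportional to $\prod_ke^{\varepsilon z_kT(\psi_k)}$. The signs are independent under it, with means $\tanh(\varepsilon T(\psi_k))$.

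For any decision, the posterior mean of $\sum_kx_kz_k$ is thus at most
$$\tau\varepsilon T(E)=O_P(\tau\varepsilon n)=o_P(\varepsilon\sqrt{nK}).$$
Its posterior standard deviation is at most $\tau\sqrt K=o(\varepsilon\sqrt{nK})$. The Bayes probability of success therefore tends to zero for every procedure.

By (C.3), the same holds in $\mathcal E_n$, which is a restriction of $\mathcal E(W_n^+,\emptyset)$ up to a negligible error. Hence the Le Cam distance tends to one. ∎

## F. Proof of Proposition 1

*Case 1.* Take independent samples for the two boundary conditions. Wherever these differ within range of an end of $\Lambda$, cut the stretch between $B$ and that end into intervals of length $R$. Each interval is empty in both samples with conditional probability at least $e^{-2\bar\lambda R}$. So each stretch contains a common empty interval, except with exponentially small probability.

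On that event, exchange the two samples on the side containing $B$ of the outermost such intervals. This preserves their joint law, which gives (C.3).

*Case 2.* This is the argument of Michelen and Perkins [23]. A boundary condition amounts to an activity function $z\le\beta$. Their recursion for the one-point density is
$$\rho_z(u)=z(u)\exp\Big(-\int\big(1-\phi(|u-v|)\big)\rho_{z_{u,v}}(v)\,dv\Big),$$
where $z_{u,v}(w)$ equals $z(w)\phi(|u-w|)$ if $|u-w|<|u-v|$, and $z(w)$ otherwise.

The function $e^{-x^2/2}$ is $e^{-1/2}$-Lipschitz. In the variable $\sqrt\rho$, the recursion is therefore Lipschitz for the sup norm with constant $(\beta\int(1-\phi)/e)^{1/2}$, which is uniformly less than one. Each iteration moves a distance at most $R$. So a change of activity has a uniformly exponentially small effect on distant one-point densities.

Now reveal $X\cap B$ in the order of the first coordinate. The conditional intensity given the past is again a one-point density of this kind. Coupling the two processes along this order gives (C.3).

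*Case 3.* Construct both laws from the same dominating birth-and-death process by the ancestor construction of [13]. The two samples agree in $B$ unless a chain of ancestors starting in $B$ comes within $R$ of $\omega\triangle\omega'$. Each step of a chain has length at most $R$, and the expected number of chains with $k$ steps is at most $\bar\lambda|B|(\bar\lambda|B(0,R)|)^k$. This gives (C.3). ∎
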